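\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ul}{\underline}
\newcommand{\tL}{\tilde\Lambda}
\newcommand{\pd}{\partial}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\im}{\operatorname{im}}

\begin{document}

\title{Quilted Floer cohomology and figure eight bubbles}
\author{Claude}
\date{Autonomous unpublished manuscript}

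\begin{abstract}
We remove the embeddedness hypothesis from the geometric composition theorem of Wehrheim and Woodward. For monotone or exact Lagrangian correspondences in general position, the mod $2$ count of figure eight bubbles defines a cochain on the immersed composition. We show that it solves the Maurer--Cartan equation at the double points, and that the Floer differential twisted by it equals the quilted differential with a sufficiently thin strip. This establishes the isomorphism conjectured by Bottman and Wehrheim in the monotone and exact cases.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Quilted Floer cohomology assigns a group $HF(\ul L)$ to a cyclic sequence $\ul L$ of Lagrangian correspondences $L_{j(j+1)}\subset M_j^-\times M_{j+1}$. It was introduced by Wehrheim and Woodward, whose main theorem \cite[Theorem 5.4.1]{WW} is an isomorphism
\begin{equation}\label{iso}
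HF(\ldots,L_{01},L_{12},\ldots)\cong HF(\ldots,L_{01}\circ L_{12},\ldots)
\end{equation}
for monotone sequences in which the composition $L_{01}\circ L_{12}$ is {\em embedded}. Their proof lets the width $\delta$ of the strip in $M_1$ tend to zero.

Embeddedness cannot be arranged by perturbation. A generic composition is an immersion with transverse double points, and for such compositions \eqref{iso} is false (Example \ref{ex}). The cause is that energy can concentrate at the scale $\delta$ and produce a {\em figure eight bubble}: two half-planes in $M_0$ and $M_2$, joined by a strip in $M_1$. Bottman and Wehrheim \cite{BW} conjectured that the count of these bubbles is a bounding cochain on $L_{01}\circ L_{12}$ which repairs \eqref{iso}; see also \cite[Conjecture A.3.1]{CHKK}.

In this paper we prove this for monotone and exact sequences, with $\Z_2$ coefficients. For an ordered double point $y$ let $b(y)$ be the number of rigid figure eight bubbles asymptotic to $y$. Let $\pd^b$ count rigid Floer trajectories for the composed sequence with any number of corners, a corner at $y$ having weight $b(y)$. We show that these counts are finite, that $b$ solves the Maurer--Cartan equation at every double point, and that the quilted differential satisfies
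$$
\pd_\delta=\pd^b\qquad\text{for all sufficiently small }\delta .
$$
The last identity comes from a bijection of moduli spaces. It gives
\begin{equation}\label{newiso}
HF(\ldots,L_{01},L_{12},\ldots)\cong HF(\ldots,(L_{01}\circ L_{12},b),\ldots),
\end{equation}
induced by the identity on generators. The precise statement is Theorem \ref{main}. It uses no monotonicity beyond that of \cite{WW}, and its transversality hypotheses hold after a small Hamiltonian isotopy.

The analysis of the embedded case is in \cite{WW2}, and Lekili and Lipyanskiy \cite{LL} found a proof of that case without strip shrinking. For immersed compositions, Bottman \cite{Bo} proved width-independent Sobolev estimates and removal of the figure eight singularity, and Bottman and Wehrheim proved a compactness theorem \cite{BW} and constructed finite dimensional reductions away from bubbling \cite{BW2}. Zhang \cite{Zh} studied examples on surfaces. The most general result is due to Fukaya \cite{Fu}. Using Kuranishi structures over $\R$, and no monotonicity, he constructs {\em some} bounding cochain for which composition is compatible with Floer theory. His cochain is determined algebraically, and he records the figure eight form of the conjecture as open \cite[Remark 1.6(3)]{Fu}. To our knowledge no gluing theorem for figure eight bubbles was available. Our result identifies the cochain geometrically, holds on chain level, and works in characteristic $2$. It does not recover the non-monotone cases of \cite{Fu}; see Remark \ref{limits}.

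The proof has three steps. First, we use H\"older norms taken only in the direction along the seams, and treat the seam conditions as equations. The elliptic and quadratic estimates then hold with constants independent of $\delta$. Norms of this kind appear in \cite{DK}, and the passage from a resolvent bound to a H\"older estimate is the multiplier argument of \cite{ABB}. Second, we show that every bubble tree at a double point has nonnegative index, and that index zero forces a single figure eight. This combines monotonicity with a version of the disk decomposition of Lazzarini \cite{La} and Perrier \cite{Pe}. Third, we glue figure eights into the corners of a trajectory. The uniform inverse is obtained by blow-up in scale-invariant norms, in the manner of \cite{PR}.

\medskip
\noindent{\bf Notation and Organization:}
The assumptions (A1--3) and (P1--3) are stated in Section \ref{folding}, and the moduli spaces in Section \ref{moduli}. Section \ref{est} contains the estimates. Section \ref{eights} treats Fredholm theory, transversality and the index inequality. Section \ref{shrink} proves compactness, gluing and the main theorem, and Section \ref{app} gives two applications. We write $z=s+it$, and $\HH$ for the closed upper half-plane. All counts are mod $2$.

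\section{Immersed composition}

\subsection{Folding}\label{folding}

Let $\ul L=(L_{01},\ldots,L_{\ell(\ell+1)})$ be a cyclic sequence with $M_{\ell+1}=M_0$ and $\ell\ge1$. We compose its first two members. Our assumptions are (M1--2), (L1--2) and Remark 5.2.3 of \cite{WW}, for a fixed $\tau\geq0$.
\begin{itemize}
\item[\bf(A1)] Each $M_j$ is connected and $[\omega_j]=\tau c_1(M_j)$. It is compact if $\tau>0$ and convex at infinity if $\tau=0$.
\item[\bf(A2)] Each $L_{j(j+1)}$ is compact, oriented and monotone with constant $\tau$.
\item[\bf(A3)] Area and Maslov index of quilted cylinders with seams in $\ul L$ satisfy $2\area=\tau\mu$.
\end{itemize}
For $\tau=0$ all almost complex structures are split and of contact type outside a compact set. The maximum principle then confines all solutions to a fixed compact set. Put
$$
P=M_0^-\times M_2,\quad M=M_1\times M_1^-,\quad L=L_{01}\times L_{12}\subset P\times M,\quad K=\Delta_{M_1}\subset M .
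$$
Similarly let $Q=\prod_{j=3}^\ell M_j^-\times M_j$, let $K'\subset Q$ be the product of the diagonals, and let $L'\subset P\times Q$ be the product of the remaining correspondences (the diagonal of $M_0$ if $\ell=1$). We assume $\dim P=2n>0$. The {\em generators} are the points $(p,m,m')\in P\times K\times K'$ with $(p,m)\in L$ and $(p,m')\in L'$. We say that $\ul L$ is in {\em general position} if the following hold.
\begin{itemize}
\item[\bf(P1)] $L$ is transverse to $P\times K$.
\end{itemize}
Then $\tL=L\cap(P\times K)$ projects to $P$ by a Lagrangian immersion $\iota$ with image $\Lambda=L_{01}\circ L_{12}$ \cite[Lemma 2.0.5]{WW}.
\begin{itemize}
\item[\bf(P2)] The only multiple points of $\iota$ are transverse double points.
\item[\bf(P3)] The generators are cut out transversely, and none lies over a double point.
\end{itemize}

\begin{lemma}\label{generic}
General position is achieved by arbitrarily small Hamiltonian isotopies of the correspondences.
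\end{lemma}
\begin{proof}
Hamiltonian vector fields take arbitrary values at finitely many distinct points. Distinct points of $\tL$ over one point of $P$ have distinct $M_1$-coordinates. So they have distinct components in both $L_{01}$ and $L_{12}$, and can be moved independently. Parametric transversality therefore applies to points, pairs and triples. Triple points, and generators over double points, have expected dimension $-n<0$.
\end{proof}

Such isotopies change neither (A1--3) nor $HF(\ul L)$. From now on we assume general position. A {\em corner} is an ordered pair $y=(y^-,y^+)$ of distinct points of $\tL$ with the same image, and $\bar y=(y^+,y^-)$.

\subsection{Moduli spaces}\label{moduli}

We call a compatible $J$ on $P$ {\em adapted} if it is integrable near $\Lambda$, and $\Lambda$ is locally $\R^n$ or $\R^n\cup i\R^n$ in holomorphic coordinates; compare \cite{EES}. To construct one, take Darboux charts of the second form at the double points. Give $\tL$ a real analytic structure in which the induced charts are analytic, and plumb a complexification of $\tL$ along them. Take a partition of unity $\chi_a$ which near the double points uses only these charts. Then $\sum\chi_a(\operatorname{Re}z_a)|\operatorname{Im}z_a|^2$ is a K\"ahler potential near $\tL$. Its form vanishes on $\tL$ and is a constant multiple of the standard form near the double points. Weinstein's theorem identifies the plumbing with a neighbourhood of $\Lambda$.

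Our {\em data} consist of an adapted $J$ and compatible families $(J^8_t)_{t\in[0,1]}$ on $P\times M$ and $(J'_t)_{t\in[1/2,1]}$ on $P\times Q$. We require $J^8_t=J\oplus J_M$ near $t=1$ and $J'_t=J\oplus J_Q$ near $t=\frac12$, for fixed $J_M,J_Q$.

Let $\Sigma$ be $\R\times[0,1]$ or $\HH$. A {\em map of width $\delta>0$} is a tuple $w=(u,v,q)$ with
$$
u:\Sigma\to P,\qquad v:\R\times[0,\delta]\to M,\qquad q:\R\times[\tfrac12,1]\to Q .
$$
On the strip we take $\delta<\frac14$; on $\HH$ we omit $q$. The boundary conditions are
\begin{equation}\label{bc}
(u,v)(s,0)\in L,\quad v(s,\delta)\in K,\quad q(s,\tfrac12)\in K',\quad (u,q)(s,1)\in L'.
\end{equation}
Let $J^\delta_t$ be $J^8_{t/\delta}$ where $v$ is defined, $J'_t$ where $q$ is defined, and $J$ elsewhere. We call $\{t\le\delta\}$ the {\em layer}. A {\em solution} has finite energy and satisfies \eqref{bc} and
$$
\bar\pd w:=\pd_sw+J^\delta_t(w)\pd_tw=0 .
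$$

Solutions on the strip are quilted Floer trajectories for the sequence $(L,\Delta_P\times K,\Delta_P\times K',L')$. For fully split almost complex structures they unfold to trajectories for $\ul L$, with a strip of width $2\delta$ in $M_1$. By independence of widths and almost complex structures \cite[Proposition 5.3.2]{WW}, they compute $HF(\ul L)$. We write $\M_\delta(x_-,x_+)_j$ for the nonconstant solutions of index $j+1$ modulo translation, and $\pd_\delta$ for the differential counting $\M_\delta(x_-,x_+)_0$.

A {\em figure eight at $y$} is a solution of width $1$ on $\HH$ such that $u\to\iota(y^\pm)$ as $|z|\to\infty$, and $(u,v)\to y^\pm$ as $s\to\pm\infty$ in the layer. We write $\M_8(y)_j$ for those of index $j+1$ modulo translation; the index is defined in Section \ref{fred}.

In a solution of {\em width zero}, $v$ is a continuous function of $s$ alone, defined off finitely many points $s_1<\cdots<s_k$, and $(u(s,0),v(s))\in\tL$. At $s_i$ this path jumps from $y_i^-$ to $y_i^+$ for a corner $y_i$, called an {\em input}. On $\HH$ we require it to tend to $y^\pm$ as $s\to\pm\infty$ for a corner $y$, the {\em output}. These are the usual holomorphic strips and polygons of immersed Floer theory \cite{AJ}.

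Let $G$ be the group of translations if $\Sigma$ is the strip, and of real affine maps if $\Sigma=\HH$. The virtual dimension of a width zero solution $u$ is $e(u)=\ind(u)+k-\dim G$, where $\ind$ is the index with the corners held fixed. We write $\M_0(x_-,x_+;\ul y)$ and $\cP(y;\ul y)$ for the nonconstant solutions on the strip and on $\HH$ with inputs $\ul y=(y_1,\ldots,y_k)$ and $e=0$, modulo $G$. Here $k=0$ is allowed.

\begin{definition}
A {\em configuration} $c=(u;w_1,\ldots,w_k)$ consists of an element $u$ of $\M_0(x_-,x_+;\ul y)$ or $\cP(y;\ul y)$, together with $w_i\in\M_8(y_i)_0$. Solutions $w^\nu$ of widths $\delta_\nu\to0$ {\em converge to $c$} if, after applying elements of $G$:
\begin{enumerate}
\item $w^\nu\to u$ without bubbling away from the corners $s_i$;
\item $w^\nu(s_i^\nu+\delta_\nu\,\cdot)\to w_i$ without bubbling, for some $s_i^\nu\to s_i$;
\item the energies converge to $E(u)+\sum E(w_i)$.
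\end{enumerate}
\end{definition}

\section{Estimates independent of the width}\label{est}

\subsection{H\"older estimates}

Embed the targets in Euclidean spaces and fix $0<\alpha<1$. On a square $B$ put
$$
\|f\|_Y=\|f\|_\infty+\operatorname*{ess\,sup}_{s,s',t}\frac{|f(s,t)-f(s',t)|}{|s-s'|^\alpha},\qquad
\|\xi\|_X=\|\xi\|_Y+\|\pd_s\xi\|_Y+\|\pd_t\xi\|_Y .
$$
Each component is measured where it is defined. The space $Y$ is a Banach algebra and asks for no regularity in $t$, so the rapid $t$-dependence of $J^\delta_t$ is invisible to it. Elements of $X$ are Lipschitz and are $C^{1,\alpha}$ on horizontal lines. By interpolation, $\pd_s\xi$ is equicontinuous on bounded subsets of $X$. Estimates on a square $B_r(z)$ of radius $r$ are understood after rescaling it to $B_1$, so the width may be any positive number.

Let $\beta(w)$ be the normal displacement of the boundary values of $w$ from the Lagrangians in \eqref{bc}, in fixed tubular neighbourhoods. We measure
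$$
\F(w)=(\bar\pd w,\beta(w))\qquad\text{in}\qquad Z=Y\oplus C^{1,\alpha}.
$$
Use the exponential map and parallel transport of a fixed product metric. Then $\xi\mapsto\F(\exp_w\xi)$ is a smooth map $X\to Z$ near $0$. Since $Y$ is an algebra, {\em its first two derivatives are bounded in terms of $\|w\|_X$ alone}. We denote its derivative at $0$ by $D_w$.

\begin{lemma}\label{model}
Let $\Lambda_L\subset V\times W$ and $\Lambda_K\subset W$ be Lagrangian subspaces of symplectic vector spaces. Let $J(t)$ be a bounded measurable family of compatible complex structures, on $V\times W$ for $t\le\delta$ and on $V$ for $t>\delta$. Suppose that $\delta\ge\delta_0$ or that $\Lambda_L\pitchfork V\times\Lambda_K$. Then every compactly supported $\xi=(\xi_V,\xi_W)\in X$ of width $\delta$ on $\HH$ satisfies
$$
\|\xi\|_X\le C\bigl(\|f\|_Y+\|h\|_{C^{1,\alpha}}+\|\xi\|_\infty\bigr).
$$
Here $f=\pd_s\xi+J(t)\pd_t\xi$, and $h$ consists of the components of $\xi(s,0)$ and $\xi_W(s,\delta)$ normal to $\Lambda_L$ and $\Lambda_K$. The constant depends only on $\delta_0$, $\alpha$, $\|J\|_\infty$ and, when $\delta<\delta_0$, the angle of transversality.
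\end{lemma}
\begin{proof}
We first reduce to $h=0$ by subtracting a function of $X$-norm $O(\|h\|)$ with boundary data $h$. If $\delta\ge\delta_0$, use cutoffs in $t$. If $\delta<\delta_0$, transversality lets us choose this function independent of $t$ across the layer.

Choose $T>1+\delta$ beyond the support, and impose any Lagrangian condition at $t=T$. With these boundary conditions $A=J(t)\pd_t$ is self-adjoint for the $L^2$-metric $\int\omega(\cdot,J(t)\cdot)\,dt$. We claim that $R(\kappa)=(i\kappa+A)^{-1}$ satisfies
\begin{equation}\label{res}
\|R(\kappa)\|_{L^\infty\to L^\infty}\le C/|\kappa|\qquad(\kappa\in\R,\ |\kappa|\ge1).
\end{equation}
Rescale $t$ so that $|\kappa|=1$; this only lengthens the intervals. If $(i\kappa+A)\zeta=g$, then self-adjointness and the equation give $\|\zeta\|_{H^1}\le C\|g\|_{L^2}$. This bounds $\|\zeta_V\|_\infty$, and also $\|\zeta_W\|_\infty$ if the rescaled width is at least $\delta_0$. Otherwise transversality holds. It is equivalent to $\Lambda_L\cap(0\times\Lambda_K)=0$, so
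$$
|\zeta_W(0)|\le C\bigl(|\zeta_V(0)|+\operatorname{dist}(\zeta_W(0),\Lambda_K)\bigr)\le C\bigl(|\zeta_V(0)|+\|\pd_t\zeta_W\|_{L^2}\bigr).
$$
In both cases $\|\zeta\|_{H^1}+\|\zeta\|_\infty\le C\|g\|_{L^2}$. Apply this to $e^{-\epsilon|t-t_0|}\zeta$, which satisfies the same boundary conditions. For small fixed $\epsilon$ the commutator is absorbed, and $|\zeta(t_0)|\le C\|e^{-\epsilon|t-t_0|}g\|_{L^2}\le C\|g\|_\infty$. This proves \eqref{res}.

Since $R'=-iR^2$, we get $\|R^{(m)}(\kappa)\|\le C_m|\kappa|^{-1-m}$. Let $\xi_j,f_j$ be the Littlewood--Paley pieces in $s$ with frequencies $|\kappa|\sim2^j$. For $j\geq1$ we have $\xi_j=G_j*f_j$, where $G_j$ is the inverse Fourier transform of $R$ cut off to these frequencies. Two integrations by parts give $\|G_j(s)\|_{L^\infty\to L^\infty}\le C(1+2^j|s|)^{-2}$. Hence
$$
\|\xi_j\|_\infty\le C2^{-j}\|f_j\|_\infty\le C2^{-j(1+\alpha)}\|f\|_Y .
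$$
The low frequency part is bounded by $C\|\xi\|_\infty$. This bounds $\xi$ and $\pd_s\xi$ in $Y$. Finally $\pd_t\xi=J(t)(\pd_s\xi-f)$.
\end{proof}

\begin{proposition}\label{schauder}
Given $C_0$ there are $C,\eta_0>0$, independent of the width, such that:
\begin{enumerate}
\item If $\|w\|_{X(B_1)}\le C_0$ and $|\beta(w)|\le\eta_0$, then
$$\|\xi\|_{X(B_{1/2})}\le C\bigl(\|D_w\xi\|_{Z(B_1)}+\|\xi\|_{L^\infty(B_1)}\bigr).$$
\item If $w$ is a solution with $|\nabla w|\le C_0$ on $B_1$, then $\|w\|_{X(B_{1/2})}\le C$.
\end{enumerate}
\end{proposition}
\begin{proof}
Cover $B_{1/2}$ by squares of a small radius $r$, which $w$ maps into Darboux charts. Cut off, and freeze the coefficients in the variable $s$ only. If the width is below a suitable $\delta_0$, the gradient bound puts the values of $w$ in the layer close to $\tL$. By (P1) the frozen boundary conditions are then uniformly transverse. So Lemma \ref{model} applies for every width. The region where $q$ is defined is a reflected layer of large width.

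In (1) the errors from freezing are at most
$$C(r^\alpha+\eta_0)\|\xi\|_X+C_r(\|\xi\|_\infty+\|\nabla\xi\|_\infty).$$
The equation bounds $\|\pd_t\xi\|_\infty$ by $\|\pd_s\xi\|_\infty$, $\|\xi\|_\infty$ and the data. Interpolation in $s$ and iteration over nested squares absorb the errors, as in the usual Schauder estimate.

For (2) apply the same argument to $w-w_0$, where $w_0$ is a value of $w$ in the chart. The coefficient $J^\delta_t(w)$ is Lipschitz in $s$. The boundary datum satisfies $h'=(d\beta(w_0)-d\beta(w))\pd_sw$, so the H\"older seminorm of $h'$ is at most $Cr\|w\|_X+C$.
\end{proof}

\begin{remark}\label{facts}
We will use three consequences repeatedly.
\begin{enumerate}
\item Two maps which are bounded in $X$ for an exponent $\alpha'>\alpha$, are uniformly close, and have $\bar\pd$ small in $Y$, are close in $X$. Indeed, interpolate in $s$ and use $\pd_tw=J^\delta_t(w)(\pd_sw-\bar\pd w)$.
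\item Suppose that the widths tend to zero, that $w^\nu,\xi^\nu$ are bounded in $X$, and that $\F(w^\nu)$ and $D_{w^\nu}\xi^\nu$ tend to $0$. By Arzel\`a--Ascoli a subsequence converges, together with its $s$-derivatives, to a solution of width zero and a solution $\xi$ of its linearization. The boundary condition is $(\xi_P(s,0),\xi_M(s))\in T\tL$. Since $\iota$ is an immersion, $\xi_P=0$ implies $\xi_M=0$.
\item Consider the width zero linearization at a constant corner on $\HH\setminus\{0\}$, or at a constant generator on the strip. In strip coordinates it is $\pd_s+A$, with $A$ self-adjoint and invertible by (P2) or (P3). So its bounded solutions vanish.
\end{enumerate}
\end{remark}

\subsection{Small energy}

\begin{lemma}\label{eps}
For each $\eta>0$ there is $\epsilon>0$ such that a solution of any positive width with energy at most $\epsilon$ on $B_r(z)$ has $r|\nabla w|\le\eta$ on $B_{r/2}(z)$. (On the strip we take $r\le1$.)
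\end{lemma}
\begin{proof}
Take a sequence of counterexamples with energy tending to $0$. Rescale about a point which nearly maximizes $|\nabla w|$ times the distance to $\pd B_r(z)$. We obtain solutions on $B_1$ with bounded gradient and with $|\pd_sw|\ge c>0$ at the centre. By Proposition \ref{schauder}(2), $\pd_sw$ is equicontinuous. So $\pd_su$ and $\pd_sq$ tend to $0$ uniformly near the centre, and so does $\pd_sv$ if the widths stay positive. If they tend to zero, the limit satisfies $(u(s,0),v(s))\in\tL$, and $\pd_su=0$ forces $\pd_sv=0$. This is a contradiction.
\end{proof}

Let $w$ have small energy on a half-annulus $r\le|z-s_0|\le R$ with $r\ge\delta$. By Lemma \ref{eps} it is nearly constant on each half-circle of radius between $2r$ and $R/2$. The two endpoints of such a half-circle are then close to two points of $\tL$ with nearby images. By (P2), either these points are close in $\tL$, or they are close to the two points of a corner $y$. The alternatives are exclusive, so the same one holds for all radii. In the second case we say that $w$ {\em stays near $y$}; its distance to $y$ tends to zero with the energy. Likewise, a solution of small energy on a long part of the strip stays near one generator.

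Fix $\hbar>0$ such that energy at most $4\hbar$ is small enough for these conclusions, and for a gradient bound in Lemma \ref{eps}. A sequence of solutions of bounded energy then has a subsequence converging away from finitely many {\em singular points}, each carrying mass at least $4\hbar$. A limit of width zero extends over each of these points, either smoothly or with a corner, by removal of singularities for immersed boundary conditions \cite{IS}, \cite[Appendix A]{Bo}.

\section{Figure eight bubbles}\label{eights}

\subsection{Fredholm theory and index}\label{fred}

Given a weight $\rho$ on $\Sigma$, define global norms $X$ and $Z$ as the supremum over $z$ of the rescaled norms on $B_{\rho(z)/4}(z)$. The term $\bar\pd w$ is rescaled as a derivative. For figure eights we take $\rho=1+|z|$. By Lemma \ref{eps}, Proposition \ref{schauder}(2) and Remark \ref{facts}(1), a figure eight at $y$ converges to $y$ in these local norms as $|z|\to\infty$. A {\em cap at $y$} is a smooth map of width $1$ on $\HH$ which satisfies \eqref{bc} and equals $y$ outside a compact set.

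For a cap or figure eight, trivialize the pullbacks of $TP$ and $TM$ as $V$ and $W$, so that $TK$ becomes a constant $\Lambda_K$. Then $TL$ is a path $\Lambda_L(s)$, transverse to $V\times\Lambda_K$ for large $|s|$. The Lagrangians transverse to $V\times\Lambda_K$ with a given reduction in $V$ form a contractible space \cite[Lemma 3.1.9]{WW}. Also the Lagrangian Grassmannians of $V$ and $V\times W$ have the same fundamental group. So $\Lambda_L(s)$ deforms to $\Lambda(s)\times\Lambda_K^\perp$, keeping transversality and the reduction at the ends. We call the ordinary Cauchy--Riemann problem on $\HH$ with boundary condition $\Lambda(s)$ the {\em reduced problem}.

\begin{proposition}\label{fredholm}
For a cap or figure eight $w$, the operator $D_w:X\to Z$ is Fredholm, with the index of the reduced problem. Its cokernel is spanned by {\em test sections}, that is, smooth sections with compact support disjoint from the boundary and from $\{t=1\}$.
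\end{proposition}
\begin{proof}
For some $R$ we have
\begin{equation}\label{semi}
\|\xi\|_X\le C\bigl(\|D_w\xi\|_Z+\|\xi\|_{L^\infty(|z|\le R)}\bigr).
\end{equation}
Otherwise there are $\xi^\nu$ of norm $1$ which tend to $0$ on compact sets, with $D_w\xi^\nu\to0$. By Proposition \ref{schauder}(1), $|\xi^\nu(z_\nu)|\ge c>0$ at points $z_\nu\to\infty$. Rescaling by $|z_\nu|$ contradicts Remark \ref{facts}(2) and (3). So $D_w$ has closed range and finite dimensional kernel.

It follows that $\im D_w+F$ is closed under bounded weak$^*$ limits for every finite dimensional $F$: choose bounded preimages and use Arzel\`a--Ascoli. Boundary data can be removed modulo $\im D_w$, as in Lemma \ref{model}. Every element of $Y$ is a bounded weak$^*$ limit of test sections, since cutting off in $t$ is bounded on $Y$. Hence, {\em if the test sections span a finite dimensional subspace of the cokernel, then they span the cokernel.}

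Now deform $D_w$ to the operator with constant split complex structure, no term of order zero, and boundary condition $\Lambda(s)\times\Lambda_K^\perp$. The proof of \eqref{semi} applies along the deformation, so the index in $\Z\cup\{-\infty\}$ is constant. The final operator is the sum of the reduced operator and the operator on a strip with constant transverse boundary conditions. For both, bounded solutions with compactly supported right hand side decay exponentially in strip coordinates. So the kernel, and the cokernel on test sections, are those of the usual Sobolev theory, in which the second operator is invertible. The italicized statement gives the index formula. Applied to $D_w$, it gives the last claim.
\end{proof}

The same deformation applies to maps on the strip. So all our indices are indices of ordinary Cauchy--Riemann operators, and they add under gluing at corners. For a cap $\cC$ put $d(\cC)=\ind(\cC)-1$.

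A {\em polygon} is a $J$-holomorphic disk with boundary lifting to $\tL$ away from $c\geq0$ corners. If all corners are read as outputs, an input $y$ becomes $\bar y$. All corners are right angles, so Riemann--Roch gives
\begin{equation}\label{RR}
\ind(u)=n+\mu(u)-cn/2 .
\end{equation}
Here $\mu(u)$ is the rotation number of $\det^2T\Lambda$ along the smooth boundary arcs. By Chern--Weil theory it is the integral of a fixed $2$-form over $u$ plus that of a fixed $1$-form on $\tL$ over the boundary. We define $\mu$ of a cap by \eqref{RR} with $c=1$.

Polygons and caps can be glued along pairs of corners $y,\bar y$. If no corner remains, the result is a {\em closed quilt}: a map $u$ from a compact surface to $P$, with an annulus $v$ along each boundary circle, satisfying \eqref{bc}. By \eqref{RR} and additivity, its Maslov index is the sum of the numbers $\mu$ of its pieces.

\begin{lemma}\label{mono}
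If the boundary loops of a closed quilt are contractible in $P$, then $2\area=\tau\mu$ and $\mu$ is even. Two caps at the same corner satisfy
$$2(\area\cC-\area\cC')=\tau(d(\cC)-d(\cC')),\qquad d(\cC)-d(\cC')\in2\Z .$$
\end{lemma}
\begin{proof}
Evenness follows from orientability. If the surface is a disk, the quilt unfolds to a quilted sphere. Joining this to the other correspondences by paths gives a quilted cylinder with the same area and index, and (A3) applies. In general, filling the boundary loops by disks writes the quilt as a sum of quilted spheres and a closed surface in $P$, to which (A1) applies. For the last claim glue $\cC$ to the reflection of $\cC'$.
\end{proof}

By a {\em closed class} we mean the class of a sphere, a quilted sphere, or a disk on $L$, $L'$, $\Delta_P\times K$ or $\Delta_P\times K'$. A closed class of positive area has Maslov index at least $2$, and attaching it to a map adds this number to the index.

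\subsection{Transversality}

A polygon is {\em simple} if its injective points are dense. Regularity of a solution of width zero refers to the linearization in which the corners may move. For $n=1$ every nonconstant polygon is regular and has $e\ge0$, by automatic transversality \cite[Section 13a]{Se}.

\begin{proposition}\label{trans}
There are data for which all simple polygons, all figure eights and all width zero solutions on the strip are regular. They are obtained by choosing $J$ generically away from $\Lambda$, and then $J^8$ and $J'$ generically.
\end{proposition}
We call such data {\em regular}.
\begin{proof}
Let $n\ge2$, and fix $J$ on a small closed neighbourhood $U$ of $\Lambda$ on which $\omega$ has a primitive vanishing on $\Lambda$. A nonconstant polygon has positive area, so it leaves $U$. If it is simple, it has an injective point outside $U$, and the argument of \cite[Section 3.2]{MS} applies.

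For the other cases we use \cite[Theorem 4.3]{FHS}. For a nonconstant solution on $\R\times(t_0,t_1)$ with limits as $s\to\pm\infty$, it gives a dense set of points $(s,t)$ at which $\pd_sw\ne0$ and $w(s,t)$ is neither a limit nor another value $w(s',t)$.

A figure eight is nonconstant in the layer, since $y^-\ne y^+$. Let $\eta\neq0$ be a functional annihilating $\im D_w$ and all variations of $J^8$. By Proposition \ref{fredholm} its restriction to test sections is nonzero. This restriction solves the adjoint equation, so it is smooth. Variations of $J^8$ at the points above show that it vanishes in the layer. Since $J^8$ is split near $t=1$, the $P$-component solves an equation of its own across $t=1$, and so vanishes everywhere by unique continuation. This is a contradiction. So the universal moduli space is regular. It is separable because solutions converge at infinity, and the Sard--Smale theorem applies.

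A width zero solution on the strip which is constant on $\{\frac12<t<1\}$ is constant by unique continuation. It then has no corners by (P3), and is regular. For all others, vary $J'$ in the same way.
\end{proof}

\subsection{An index inequality}

From now on the data are regular. Polygons which are not simple may still fail to be regular for $n\ge2$. To control them we need the following variant of the decomposition theorems in \cite{La,Pe}. We include a proof, because we need the statement in the universal cover $\hat P$ of $P$.

\begin{lemma}\label{decomp}
Let $u$ be a nonconstant polygon with lift $\hat u$ to $\hat P$. There are simple polygons $u_1,\ldots,u_N$, not necessarily distinct, with lifts such that $\hat u=\sum\hat u_j$ as currents. If $N=1$ then $u$ is simple.
\end{lemma}
\begin{proof}
Since $J$ is adapted, $u$ extends across its boundary by reflection. At a corner it is a holomorphic function of $z^{1/2}$. So its domain is a piecewise analytic closed disk $D$ in an open disk $D'$ to which $u$ extends. By the local theory of $J$-holomorphic curves \cite[Section 2.5, Appendix E]{MS}, the germs of the image form a connected Riemann surface $S$. Moreover $u=\bar u\circ\phi$, with $\phi:D'\to S$ holomorphic and $\bar u$ injective off a countable set. The set $\Gamma=\phi(\pd D)$ is a finite union of analytic arcs, hence a finite connected graph.

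Let $\tilde\Gamma$ be its preimage in the universal cover $\tilde S$, and lift $\phi$ to $\tilde\phi$. The multiplicity of $\tilde\phi|_D$ is locally constant off $\tilde\Gamma$. So $\tilde\phi_*[D]=\sum m_\Omega[\Omega]$, a finite sum with $m_\Omega>0$ over relatively compact components $\Omega$ of $\tilde S\setminus\tilde\Gamma$.

Each such $\Omega$ is a disk which injects into $S$. If $\tilde S$ is a sphere, this holds because $\tilde\Gamma=\Gamma$ is connected. Otherwise $\tilde S$ is a plane, and the deck group is torsion free and preserves a metric. Suppose $\Omega$ is not simply connected. Then it surrounds a compact component $\Gamma_1$ of $\tilde\Gamma$, and is surrounded by another component $\Gamma_2$. So $\Gamma_2$ encloses more area than $\Gamma_1$. This is impossible, since all components are translates of each other. Finally the stabilizer of $\Omega$ is finite, hence trivial.

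The Riemann map of $\Omega$ extends continuously to the closed disk. Its composition with $\bar u$ meets the double points at only finitely many boundary points, so it is a simple polygon. Take $m_\Omega$ copies of it, and use the lift of $\tilde S\to P$ to $\hat P$ determined by $\hat u$. If $N=1$, then $\phi|_D$ is injective off a graph, so $u$ is simple.
\end{proof}

\begin{proposition}\label{ineq}
Let $u$ be a polygon, possibly constant, with output $y$ and inputs $y_1,\ldots,y_k$. Let $\cC_i$ be caps at $y_i$ with positive area and $d(\cC_i)\ge0$. Let $\cC$ be the cap obtained by attaching these, and $l\geq0$ closed classes $A_j$ of positive area, to $u$. Assume $\area\cC>\area\cC_i$ for all $i$. Then $d(\cC)\ge1$. If $d(\cC)=1$, then $l=0$, all $d(\cC_i)=0$, and $u$ is nonconstant and regular with $e(u)=0$.
\end{proposition}
\begin{proof}
Additivity gives
\begin{equation}\label{add}
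d(\cC)=e(u)+1+\sum d(\cC_i)+\sum\mu(A_j).
\end{equation}
If some $y_i=y$, then Lemma \ref{mono} gives $\tau>0$ and $d(\cC)\ge d(\cC_i)+2\geq2$. So assume that no $y_i$ equals $y$. Then $u$ is nonconstant, since the first input of a constant polygon equals its output. For $n=1$ the claim now follows from \eqref{add}.

Let $n\ge2$. Apply Lemma \ref{decomp}, and lift the caps $\cC_i$ to $\hat P$ along with $\hat u$. Equality of currents gives $\mu(u)=\sum\mu(u_j)$. It also gives equality of the boundary curves as currents on the pullback of $\tL$, and hence of their endpoints. Read all corners as outputs, and count $\bar x$ as $-x$. Then the corners of the $\hat u_j$ add up to those of $\hat u$. So all corners of the $\hat u_j$ and of the lifted caps can be matched in pairs $x,\bar x$, except for one lift of $y$. That one belongs to some $u_j$, because no $y_i$ equals $y$.

Glue along the matched pairs. Each component without the free corner is a closed quilt of positive area which lifts to $\hat P$. By Lemma \ref{mono} it has $\mu\ge2$.

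Suppose the remaining component has $V$ pieces, of which $N_0\ge1$ are polygons, and $E\ge V-1$ matched pairs. A simple polygon with $c$ corners is regular, so $\ind+c\ge3$. Its $\mu$ is therefore at least $1+(2-n)+c(\frac n2-1)$, by \eqref{RR}. A cap with $d\geq0$ has $\mu\ge(2-n)+(\frac n2-1)$. So this component has total $\mu$ at least
$$
N_0+(2-n)V+(2E+1)(\tfrac n2-1)\ \ge\ N_0+1-\tfrac n2 .
$$
Since $d(\cC)=\mu(\cC)+\frac n2-1$, we obtain
$$
d(\cC)\ge N_0+2\,\#\{\text{closed components}\}+2l .
$$
Thus $d(\cC)\ge1$. Equality forces $N=1$ and $l=0$. Then $u$ is simple, hence regular with $e(u)\ge0$, and \eqref{add} gives the rest.
\end{proof}

\section{Strip shrinking}\label{shrink}

\subsection{Compactness}

Let $w^\nu$ be solutions of widths $\delta_\nu\to0$ and bounded energy on a half-disk $D_r$ centred at $0$. Suppose that they converge away from $0$ to a solution of width zero with an input $y$ at $0$. Then $0$ is a singular point; let $m\ge4\hbar$ be its mass. Cutting $w^\nu$ off to $y$ along a small half-circle gives a cap $\cC^\nu$. Its homotopy class is well defined for large $\nu$, and $\area\cC^\nu\to m$. In the same way, a singular point which is not a corner gives a closed class of positive area.

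\begin{proposition}\label{cluster}
After passing to a subsequence, $d(\cC^\nu)=d$ is constant and $d\ge0$. If $d\le1$, one of the following holds.
\begin{enumerate}
\item For some $s_\nu\to0$, the maps $w^\nu(s_\nu+\delta_\nu\,\cdot)$ converge without bubbling to an element of $\M_8(y)_d$ of energy $m$.
\item $d=1$, and after affine rescaling $w^\nu$ converges to a configuration of total energy $m$ whose polygon is regular and has output $y$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use induction on $\lfloor m/\hbar\rfloor$, choosing scales as in \cite[Section 4.7]{MS}. Shrink $r$ so that the limit has energy less than $\hbar$ on $D_r$. Let $\lambda_\nu$ be the least $\lambda\ge\delta_\nu$ for which some half-disk $D_\lambda(s_\nu)\subset D_r$ carries energy at least $m-\hbar$. Then $\lambda_\nu\to0$ and $s_\nu\to0$, and the rest of $D_r$ has energy less than $3\hbar$ for large $\nu$. So $w^\nu$ stays near $y$ on the intervening neck. It follows that the limit at scale $\lambda_\nu$ is asymptotic to $y$. It also follows that $\cC^\nu$ is homotopic to this limit with the classes of its singular points attached. Areas and indices therefore add.

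Suppose that $\lambda_\nu/\delta_\nu$ is bounded. Rescaling by $\delta_\nu$ gives a figure eight $w$ at $y$, with closed classes $A_j$ of positive area at its singular points. Then $d=d(w)+\sum\mu(A_j)$. Since $w$ is regular and nonconstant, $d(w)\ge0$. So $d\ge0$, and $d\le1$ excludes singular points. This is case (1).

Otherwise we may assume $\delta_\nu/\lambda_\nu\to0$. Rescaling by $\lambda_\nu$ gives a polygon with output $y$. By minimality of $\lambda_\nu$, each of its inputs has mass at most $m-\hbar$. By induction the caps at the inputs have $d\ge0$. Proposition \ref{ineq} now gives $d\ge1$. If $d=1$, it shows that the polygon is regular and rigid, that it has no other singular points, and that every input has $d=0$. By induction each input is in case (1). This is case (2).
\end{proof}

\begin{proposition}\label{compact}
\begin{enumerate}
\item For small $\delta$ there is no nonconstant trajectory of index at most $0$. Every sequence $w^\nu\in\M_{\delta_\nu}(x_-,x_+)_0$ with $\delta_\nu\to0$ has a subsequence converging to a configuration.
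\item $\M_8(y)_0$ is finite. Every sequence in $\M_8(y)_1$ has a subsequence converging in $\M_8(y)_1$ or to a configuration.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) By (A3), nonconstant trajectories of index at most $1$ have bounded energy. By Lemma \ref{eps}, a subsequence converges to a broken trajectory $u^1,\ldots,u^N$ of width zero with singular points, and stays near generators between the pieces. If $u^j$ has $k_j$ corners, additivity gives
$$
\ind(w^\nu)=\sum_j\bigl(\ind(u^j)+k_j\bigr)+\sum_{\text{corners}}d(\cC)+\sum_{\text{other singular points}}\mu(A).
$$
A nonconstant $u^j$ contributes at least $1$ by regularity. A constant one has index $0$ and no corners, but carries a singular point. Each $\mu(A)\ge2$, and each $d(\cC)\ge0$ by Proposition \ref{cluster}. So the index is at least $1$. In case of equality there is a single piece, it is rigid, and its only singular points are corners with $d=0$. These are in case (1) of Proposition \ref{cluster}. The areas add, so the energies converge.

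(2) The energy is constant on $\M_8(y)_d$ by Lemma \ref{mono}. Rescale the sequence to widths $\delta_\nu\to0$ so fast that it converges to the constant $y$ away from $0$, and apply Proposition \ref{cluster}. In case (1) no energy escapes to infinity, so the convergence is uniform. By Remark \ref{facts}(1) it holds in $X$. Thus the $0$-manifold $\M_8(y)_0$ is compact.
\end{proof}

\subsection{Gluing}

Every configuration has a regular main component: on the strip by Proposition \ref{trans}, and on $\HH$ by \eqref{add} and Proposition \ref{ineq}. The next result uses only this regularity and that of the figure eights.

\begin{theorem}\label{glue}
Let $c=(u;w_1,\ldots,w_k)$ be a configuration. For small $\delta$ there is a regular solution $w_{c,\delta}$ of width $\delta$ and index $\dim G$. It depends continuously on $\delta$ and converges to $c$ as $\delta\to0$. If $w^\nu$ converges to $c$, then for large $\nu$ it is equivalent under $G$ to $w_{c,\delta_\nu}$ for some $\delta_\nu\to0$.
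\end{theorem}
On the strip, $G$ preserves the width, so $\delta_\nu$ is the width of $w^\nu$.
\begin{proof}
We use the weight $\rho=\delta+\min_i|z-s_i|$, truncated at $1$ on the strip. If $k=0$ we use $\rho=1$ on the strip and $\rho=1+|z|$ on $\HH$.

{\em Step 1: The approximate solution.}
Fix a large $R$. Cut off $w_i$ so that it equals $y_i$ for $|z|\ge R$. Cut off $u$ so that it is constant within $1/R$ of each corner and for $|z|\ge R$. Since all these maps converge at their punctures, the error in $Z$ tends to $0$ as $R\to\infty$. Regard the cut-off $u$ as a map $\bar w$ of width $\delta$, with $v$ independent of $t$. In the layer put
$$
\zeta(s,t)=\int_0^t\bigl(J^8_{t'/\delta}(\bar w)\pd_s\bar w-\pd_t\bar w\bigr)(s,t')\,dt' ,
$$
using parallel transport along vertical lines. For $t\ge\delta$ continue the $P$-component as $\zeta(s,\delta)$ times a fixed cutoff supported in $t<\frac14$. Then $\zeta$ vanishes near the corners and ends, and $\zeta$ and its $s$-derivatives are $O_R(\delta)$. Hence $\bar\pd(\exp_{\bar w}\zeta)=O_R(\delta)$ in $Y$ in the layer. All other errors change by $O_R(\delta)$.

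Finally insert the cut-off maps $w_i((z-s_i)/\delta)$ near the corners. Let $R=R(\delta)\to\infty$ slowly and continuously as $\delta\to0$. We obtain maps $w^0_\delta$, bounded in $X$ for an exponent $\alpha'>\alpha$, with $\|\F(w^0_\delta)\|_Z\to0$.

{\em Step 2: Corner positions and slices.}
Choose cutoffs $\chi_i$ equal to $1$ near $s_i$, with small disjoint supports in $\{t<\frac14\}$. For small $a\in\R^k$ let $\phi_a(z)=z+\sum a_i\chi_i(z)$. This map preserves $t$. So $w\circ\phi_a^{-1}$ is a solution exactly when $\F_a(w)=0$, where
$$
\F_a(w)=\F(w)+\Bigl(\sum_ia_iJ^\delta_t(w)\bigl(\pd_s\chi_i\,\pd_tw-\pd_t\chi_i\,\pd_sw\bigr),\,0\Bigr).
$$
Choose a point $z_i$ inside the layer with $\pd_sw_i(z_i)\ne0$, and an interior point $z_0$ with $t>\frac12$ at which the main component has nonzero derivative. We impose $k+\dim G$ linear {\em slice conditions} on $\xi$. The vector $\xi(s_i+\delta z_i)$ must be orthogonal to $\pd_sw_i(z_i)$, and $\xi(z_0)$ must be orthogonal to the values at $z_0$ of the infinitesimal action of $G$ on the main component. Let
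$$
\D_\delta:X\oplus\R^k\to Z\oplus\R^{k+\dim G}
$$
be the derivative of $(\xi,a)\mapsto\F_a(\exp_{w^0_\delta}\xi)$ at $0$, together with the slice functionals. By additivity $\ind D_{w^0_\delta}=\ind(u)+k=\dim G$. So $\D_\delta$ has index $0$.

{\em Step 3: The inverse of $\D_\delta$ is uniformly bounded.}
Otherwise there are $\delta_\nu\to0$ and $(\xi^\nu,a^\nu)$ of norm $1$ with $\D_{\delta_\nu}(\xi^\nu,a^\nu)\to0$. Away from the corners a subsequence converges to a bounded element of the kernel of the linearization at $u$ with moving corners. Since $u$ is regular and rigid, this element is tangent to the $G$-orbit. It vanishes by the slice condition. So $a^\nu\to0$, and $\xi^\nu\to0$ on compact sets away from the corners.

By Proposition \ref{schauder}(1) there are points $z_\nu$ with $|\xi^\nu(z_\nu)|\ge c>0$. After passing to a subsequence, one of three cases occurs.
\begin{itemize}
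\item $|z_\nu-s_i|=O(\delta_\nu)$. Rescaling by $\delta_\nu$ gives a nonzero element of $\ker D_{w_i}=\R\,\pd_sw_i$ which satisfies the slice condition.
\item $\delta_\nu\ll|z_\nu-s_i|\to0$. Rescaling by $|z_\nu-s_i|$ gives a nonzero bounded solution at the constant corner $y_i$.
\item $z_\nu\to\infty$. Translating on the strip, or rescaling on $\HH$, gives a nonzero bounded solution at a constant generator or corner.
\end{itemize}
The first case is absurd, and the others contradict Remark \ref{facts}(3).

{\em Step 4: Existence.}
The second derivatives of $\F_a(\exp_{w^0_\delta}\xi)$ are uniformly bounded. So there is $\epsilon>0$ such that, for small $\delta$, this map has a unique zero with $\|\xi\|_X+|a|\le\epsilon$ satisfying the slice conditions. The norm of this zero tends to $0$ with $\delta$. Put $w_{c,\delta}=(\exp_{w^0_\delta}\xi)\circ\phi_a^{-1}$.

This map is smooth by elliptic regularity. It stays near its asymptotic values, so it has finite energy by Stokes' theorem and converges to them. Its energy is that of $c$, since area is homotopy invariant. Hence it converges to $c$ as $\delta\to0$. The linearized map is still invertible at the zero. There the $a$-directions come from reparametrizations, so they lie in the image of the $\xi$-directions. Thus $w_{c,\delta}$ is regular. Continuity in $\delta$ follows from uniqueness and Arzel\`a--Ascoli.

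{\em Step 5: Uniqueness.}
Let $w^\nu$ converge to $c$. By the implicit function theorem, we can adjust $w^\nu$ by elements of $G$ tending to the identity, and then $s_i^\nu$ by $o(\delta_\nu)$, so that the slice conditions hold. Put $a_i^\nu=s^\nu_i-s_i$.

The maps $w^\nu\circ\phi_{a^\nu}$ and $w^0_{\delta_\nu}$ are uniformly close on compact parts of the main component and of the bubbles. The remaining necks and ends carry arbitrarily little energy. There, by Lemma \ref{eps}, both maps are arbitrarily close to the same corner or generator. Hence $w^\nu\circ\phi_{a^\nu}=\exp_{w^0_{\delta_\nu}}\xi^\nu$ with $\|\xi^\nu\|_\infty\to0$. Also $\rho|\nabla w^\nu|$ is bounded. Proposition \ref{schauder}(2), with exponent $\alpha'$, and Remark \ref{facts}(1) give $\|\xi^\nu\|_X\to0$. The uniqueness in Step 4 finishes the proof.
\end{proof}

\subsection{Geometric composition and the figure eight cochain}

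Let $\mathfrak w$ be the sum of the Maslov index two disk counts of the $L_{j(j+1)}$. The quilted differential squares to $\mathfrak w\cdot\mathrm{Id}$ \cite[Remark 5.4.2]{WW}, and $\mathfrak w=0$ if all minimal Maslov numbers are at least $3$.

\begin{theorem}\label{main}
Let $\ul L$ satisfy {\rm(A1--3)}, with $\dim M_0+\dim M_2>0$. Suppose that it is in general position, as can be arranged by Lemma \ref{generic}. Choose regular data, which exist by Proposition \ref{trans}. Then:
\begin{enumerate}
\item Each $\M_8(y)_0$ is finite, and there are only finitely many configurations. Put
$$b(y)=\#\M_8(y)_0\in\Z_2,\qquad b(\ul y)=b(y_1)\cdots b(y_k).$$
\item For small $\delta$ the space $\M_\delta(x_-,x_+)_0$ is regular, and gluing is a bijection
$$
\bigsqcup_{k\ge0}\ \bigsqcup_{\ul y}\ \M_0(x_-,x_+;\ul y)\times\prod_{i=1}^k\M_8(y_i)_0\ \overset{\sim}{\longrightarrow}\ \M_\delta(x_-,x_+)_0 .
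$$
Consequently $\pd_\delta=\pd^b$, where
$$
\pd^bx_-=\sum_{x_+}\ \sum_{\ul y:\,b(\ul y)\neq0}\#\M_0(x_-,x_+;\ul y)\;x_+ .
$$
\item The Maurer--Cartan equation holds at every corner $y$:
$$
\sum_{\ul y:\,b(\ul y)\neq0}\#\cP(y;\ul y)=0 .
$$
\item $(\pd^b)^2=\mathfrak w\cdot\mathrm{Id}$. If $\mathfrak w=0$, the identity on generators induces the isomorphism \eqref{newiso}, whose right hand side is the cohomology of $\pd^b$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{limits}
\begin{enumerate}
\item If the composition is embedded there are no corners, and we recover \eqref{iso} with $\Z_2$ coefficients. We do not compare orientations. The proof in \cite{WW} is also mod $2$, with signs deferred to a separate paper.
\item The full conjecture of \cite{BW} allows non-monotone and immersed correspondences carrying their own bounding cochains. We do not prove it in that generality. Section \ref{est}, Proposition \ref{fredholm} and the gluing of regular configurations do not use monotonicity. But without it, figure eights with no corner also contribute, and virtual techniques are needed to count them.
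\item For $\tau>0$ the curvature of $(\Lambda,b)$ has one more component, the count of Maslov index two configurations through a point of $\tL$. We do not compute it separately; part (4) is what is needed to define the cohomology.
\item The cochain $b$ depends on the data, while the cohomology does not. We do not compare $b$ with the cochain of \cite{Fu}.
\end{enumerate}
\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
A sequence converges to at most one configuration. Indeed, the necks and ends carry no energy in the limit. So the position and scale of the nonconstant main component are determined up to a bounded element of $G$, and those of the figure eights up to bounded translations.

For a configuration $c$ on $\HH$ with output $y$, rescaling $w_{c,\delta}$ to width $1$ gives a path $\gamma_c:(0,\delta_c]\to\M_8(y)_1$. It leaves every compact set as $\delta\to0$.

(1) The first claim is in Proposition \ref{compact}. Configurations are regular and rigid, so there are countably many. Suppose that those with given $x_\pm$, or with given output $y$, form an infinite list $c_1,c_2,\ldots$. By uniqueness of limits we can choose $\delta_\nu\to0$ such that $w_{c_\nu,\delta_\nu}$ is not equivalent to a solution glued from any of $c_1,\ldots,c_{\nu-1}$. On $\HH$ we also make this sequence leave every compact subset of $\M_8(y)_1$. By Proposition \ref{compact} a subsequence converges to some $c_j$. By Theorem \ref{glue} its members are eventually glued from $c_j$, a contradiction.

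(2) By (1) and Theorem \ref{glue}, gluing is defined on all configurations for small $\delta$, and its values are regular. It is injective for small $\delta$ by uniqueness of limits. If it were not surjective along a sequence $\delta_\nu\to0$, then Proposition \ref{compact} and the last statement of Theorem \ref{glue} would give a contradiction. Counting mod $2$ gives $\pd_\delta=\pd^b$.

(3) Each path $\gamma_c$ tends to an end of the $1$-manifold $\M_8(y)_1$. Two paths tending to the same end would meet for arbitrarily small parameters, so different configurations give different ends. Every end arises in this way, by Proposition \ref{compact} and Theorem \ref{glue}. So the number of configurations with output $y$ is the number of ends, which is even.

(4) For small $\delta$, all trajectories of index at most $1$ are regular, by (2) and Proposition \ref{compact}. So $\pd_\delta$ is unchanged by a small perturbation making all trajectories regular. It is therefore a quilted Floer differential for $\ul L$, and (4) follows from (2).
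\end{proof}

\section{Applications}\label{app}

\subsection{Exact correspondences}

Let $\tau=0$. A polygon with inputs in the support of $b$ and no output would glue to a quilted sphere of positive area, which Lemma \ref{mono} forbids. So the extra component in Remark \ref{limits}(3) is absent, and Theorem \ref{main}(3) is the entire Maurer--Cartan equation. Thus {\em a generic composition of compact oriented exact correspondences is unobstructed over $\Z_2$, with a bounding cochain given by the figure eight count}. In terms of the Legendrian lift of $\Lambda$, the area of a figure eight at $y$ is the length of the Reeb chord $y$, and Theorem \ref{main}(3) is the equation defining an augmentation \cite{EES}.

\subsection{Existence of figure eight bubbles}

By Theorem \ref{main}, any failure of \eqref{iso} forces rigid figure eights to exist.

\begin{example}\label{ex}
Let $M_0$ be a point and $M_1=M_2=T^*S^1$. Let $A,B,C,C'$ be Hamiltonian images of the zero section, with $A$ and $B$ meeting transversely in four points. Take $\ul L=(A,\,B\times C,\,C')$. By the K\"unneth theorem \cite[Theorem 5.2.6]{WW}, the group $HF(\ul L)=HF(A,B)\otimes HF(C,C')$ has rank $4$.

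The composition $A\circ(B\times C)$ is a fourfold cover of $C$. After a small generic perturbation, $\Lambda$ consists of four embedded circles, each Hamiltonian isotopic to $C$. The untwisted differential is the sum of their four Floer differentials with $C'$, so its cohomology has rank $8$. Hence \eqref{iso} fails, and $b\ne0$ for every regular choice of data.
\end{example}

\end{document}
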